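\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\CCZ}{\mathsf{CCZ}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\dec}{dec}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\tab}{tab}
\DeclareMathOperator{\tr}{tr}

\title{Quantum Codes with Transversal Implementations of\\ Arbitrary Layers of Non-Clifford Gates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
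\maketitle

\begin{abstract}
He, Vaikuntanathan, Wills and Zhang constructed nearly good, and later good, quantum codes on which a $\CCZ$ gate on any one triple of logical qubits is transversal. These codes and their successors can run many gates at once only when the triples follow a pattern built into the code. An arbitrary layer of logical gates has to be executed essentially one gate at a time.

We remove this restriction. Our main result is a family of qubit CSS codes with parameters $[[n,k=n^{1-o(1)},d=n^{1-o(1)}]]$ on which \emph{every} circuit of at most $k$ logical $\CCZ$ gates, within or across three code blocks, is implemented by a \emph{depth-one} circuit of physical $\CCZ$ gates. For each $\varepsilon>0$, we also obtain asymptotically good codes on which every such circuit has physical depth at most $n^{\varepsilon}$. The previous bound was $O(k)$.

The construction is randomized. It is based on a property that we call \emph{routability}: any list of logical bits can be moved, by a sparse linear map, into prescribed positions of a code with a multiplication property. We obtain this property together with nearly linear distance by alternating secret sharing with sparse masking. An appendix extends the main result to every fixed level of the diagonal Clifford hierarchy, including the $T$ and controlled-$S$ gates.
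\end{abstract}

\tableofcontents

\section{Introduction}

A high-rate quantum code saves space by protecting many logical qubits in one block. This saving is most useful if those qubits can also be operated on simultaneously. Transversal gates are the natural tool, since they take one time step and barely spread errors. They cannot be universal~\cite{EK09}, but they can be non-Clifford, even on asymptotically good codes~\cite{WHY25,GG25,Ngu25}. In those constructions, the transversal gate acts on all the logical qubits in one fixed way.

He, Vaikuntanathan, Wills and Zhang~\cite{HVWZ25a} asked for \emph{addressable} gates, whose logical targets can be chosen. They gave qubit codes of rate and relative distance $1/\mathrm{polylog}(n)$ on which any single logical $\CCZ$ gate is implemented in depth one. In~\cite{HVWZ25b} they made the codes asymptotically good. Both constructions use code automorphisms to align the three targets, and several gates can share a time step if they use the same automorphisms~\cite[Section~3.3]{HVWZ25a}. Gu\'emard~\cite{Gue25}, and Gasnier and Gu\'emard~\cite{GaG26}, developed this parallelism further. They implement any $\CCZ$ circuit on $k$ logical qubits per block in depth $O(k^2)$, which is the right order for dense circuits.

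Two other directions have advanced recently. Good and almost good LDPC codes now support any subset of a large, predetermined list of $\CCZ$ gates~\cite{LLHL26,TZ26,Proj26}. For single-qubit gates, where no targets have to be aligned, there are good codes on which any product of logical $T$ gates is transversal~\cite{LWC26,Mei26,SJ26}.

\paragraph{Addressing a whole layer.}
One time step of an algorithm consists of $\Theta(k)$ gates on triples that the algorithm chooses. In a typical such layer, almost no two gates use the same automorphisms, so the circuits of~\cite{HVWZ25a,HVWZ25b,Gue25,GaG26} have depth $\Omega(k)$. One can restore depth one by giving each logical qubit its own code block, but then $kd=O(n)$. To our knowledge, no depth bound polynomially better than $O(k)$ was known for arbitrary layers on good or nearly good codes.

Whether arbitrary products of $\CCZ$ gates can be addressed transversally was raised in~\cite{HVWZ25b}, with the caution that this might be impossible. Guyot and Jaques~\cite{GJ25} rule out the analogous property for $\mathsf{CZ}$ gates, for a restricted class of circuits, when the rate exceeds $1/3$. We show that a subpolynomial loss in rate and relative distance is enough to achieve it.

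\subsection{Our Results}

\paragraph{Nearly good codes on which every layer is transversal.}
A circuit has depth one if its gates act on pairwise disjoint sets of qubits. Logarithms are in base two.

\begin{theorem}\label{thm:main1}
There is an infinite family of $[[n,k,d]]_2$ CSS codes with
\[
k,\,d\;\ge\; n\cdot 2^{-34(\log n)^{2/3}(\log\log n)^{1/3}}\;=\;n^{1-o(1)}
\]
and the following property. Every circuit of at most $k$ $\CCZ$ gates on the logical qubits of three code blocks is implemented exactly by a depth-one circuit of physical $\CCZ$ gates.
\end{theorem}

Each logical gate may lie within one block or meet two or three blocks, and the logical gates may overlap. In particular, the theorem covers every depth-one logical circuit on three blocks. The code and its logical basis are fixed in advance, and no ancillas, measurements or corrections are used. The number of arbitrary gates per time step rises from one in~\cite{HVWZ25a,HVWZ25b} to $k$.

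A circuit with $G$ gates therefore takes depth $\lceil G/k\rceil$. For every $G\le\binom{k}{3}$, this is optimal in the worst case up to a factor $n^{o(1)}$ (Proposition~\ref{prop:lower}). Appendix~\ref{app} proves the corresponding theorem at every fixed level of the diagonal Clifford hierarchy.

\paragraph{Good codes with small depth.}
The loss in the code parameters can be traded for depth.

\begin{theorem}\label{thm:main2}
For every $\varepsilon\in(0,1]$ there is an infinite family of $[[n,k=\Theta(n),d=\Theta(n)]]_2$ CSS codes with the following property. Every circuit of $G$ $\CCZ$ gates on the logical qubits of three code blocks is implemented exactly by a circuit of physical $\CCZ$ gates of depth at most $n^{\varepsilon}\lceil G/k\rceil$.
\end{theorem}

For a layer, this reduces the depth on good codes from $O(k)$ to $n^\varepsilon$. All the physical gates are diagonal, so an error on one qubit spreads to at most $2n^\varepsilon$ others during the layer. The codes can also be made to keep the depth-one implementation of single gates from~\cite{HVWZ25b} (Remark~\ref{rem:both}).

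\paragraph{The routability framework.}
A CSS code is a randomized linear encoding of a message $x$, and its $Z$-distance is the number of bits that one must read to learn anything about $x$. We fix a concatenated Reed--Solomon code, the \emph{working code}, in which products can be taken slot by slot. An encoding is \emph{routable} if, for any assignment of message bits to slots, some sparse matrix turns an encoding of $x$ into a working codeword with that assignment. Three such matrices give a sparse cubic polynomial in the physical bits, and this polynomial is the desired circuit. The working code appears only in the analysis and is never prepared.

Routability is easy without $Z$-distance: a Reed--Muller codeword can be read along a curve through all the requested positions. The difficulty is that this same local decodability gives logical $Z$ operators of low weight. We resolve the conflict by alternating two operations.
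\begin{enumerate}
\item \emph{Sharing.} Secret-share the message among slightly more than $g$ parties, and encode each share with a Reed--Muller code. This multiplies both the $Z$-distance and the number of simultaneous requests by $g$. Used alone, it also multiplies the length by more than $g$.
\item \emph{Masking.} To reach $Z$-distance $d$, add to the message a sparse linear function of a random seed of roughly $d$ bits. The masked message needs no protection, and only the seed does.
\end{enumerate}
Each party needs only a $1/g$ fraction of the final distance, so masking shrinks its protected data by about the factor that sharing cost. The lengths of the levels then form a geometric series.

Several ingredients come from earlier work. Packed secret sharing is due to Franklin and Yung~\cite{FY92}, following Shamir~\cite{Sha79}. Packing several requests into one curve is used in private information retrieval~\cite{HHG13}, and serving requests from disjoint positions is the idea of batch codes~\cite{IKOS04}. Evaluation at extension-field points along subfield curves is due to Bhargava, Ghosh, Kumar and Mohapatra~\cite{BGKM22}. Our masks resemble Siegel's hash functions~\cite{Sie04}. Theorem~\ref{thm:main2} uses the distance amplification of Alon, Edmonds and Luby~\cite{AEL95}, which was applied to local codes in~\cite{KMRS17} and to quantum codes in~\cite{BGG24}. Reducing depth by duplicating qubits is standard, and appears in~\cite{HVWZ25a}. The new part is the recursion that makes these tools compatible with nearly linear quantum distance.

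\subsection{Discussion and Further Directions}

Our results are asymptotic, and the constants are far too large for practical use. Unlike the codes of~\cite{HVWZ25a}, ours are sampled at random. We make no claim about their check weights, and we give no efficient decoder.

\paragraph{Open Problem 1:} \emph{Can the loss in Theorem~\ref{thm:main1} be made polylogarithmic, or the depth in Theorem~\ref{thm:main2} subpolynomial?}

\paragraph{Open Problem 2:} \emph{Is there an explicit construction?} For Theorem~\ref{thm:main1}, randomness is used only in Lemma~\ref{lem:mask}.

\paragraph{Open Problem 3:} \emph{Can arbitrary layers be transversal on nearly good codes with low-weight checks?}

\subsection{Outline}

Section~\ref{sec:prelim} describes CSS codes as encodings and fixes parameters. Section~\ref{sec:framework} defines routability and shows that it yields $\CCZ$ circuits. Section~\ref{sec:construction} constructs routable encodings. Section~\ref{sec:main} proves the two main theorems and the lower bound. Appendix~\ref{app} treats other diagonal gates.

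\section{Preliminaries}\label{sec:prelim}

\subsection{CSS Codes as Encodings}

\begin{definition}
An \emph{encoding} of $K$ bits with length $n$ is a pair $\cE=(\cC,\dec)$, where $\cC\subseteq\FF_2^n$ is a linear code and $\dec:\cC\to\FF_2^K$ is linear and surjective. Its \emph{$X$-distance} is the least weight of a word $c\in\cC$ with $\dec(c)\ne0$. It is \emph{$d$-private} if, for every $x\in\FF_2^K$ and every set $J$ of fewer than $d$ coordinates, some $c\in\cC$ has $\dec(c)=x$ and $c|_J=0$.
\end{definition}

An encoding defines a CSS code with $X$-stabilizers $\ker(\dec)$, $Z$-stabilizers $\cC^\perp$, and logical basis
\[
\overline{|x\rangle}\;\propto\sum_{c\in\cC:\ \dec(c)=x}|c\rangle .
\]
Every CSS code arises in this way, and the two notions of $X$-distance agree.

\begin{lemma}\label{lem:privacy}
An encoding is $d$-private if and only if its CSS code has $Z$-distance at least $d$.
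\end{lemma}
\begin{proof}
A nontrivial logical $Z$ operator is a vector $z$ such that, for some $a\neq0$, we have $z\cdot c=a\cdot\dec(c)$ for all $c\in\cC$. A linear functional on $\cC$ is represented by a vector supported in $J$ exactly when it vanishes on $\cC_J=\{c\in\cC:c|_J=0\}$. So $J$ supports a nontrivial logical $Z$ operator exactly when some $a\ne0$ is orthogonal to $\dec(\cC_J)$, that is, when $\dec(\cC_J)\ne\FF_2^K$.
\end{proof}

If a diagonal circuit gives each $|c\rangle$, $c\in\cC$, a phase that depends only on $x=\dec(c)$, then it gives $\overline{|x\rangle}$ that phase. The same holds for several blocks. It therefore suffices to prove identities between phase polynomials on codewords.

We use two simple operations. \emph{Truncation} keeps only the codewords whose last few message bits are zero, and discards those message bits. \emph{Repetition} replaces each coordinate by $\Omega$ copies. Neither decreases privacy or $X$-distance, and repetition multiplies the length and the $X$-distance by $\Omega$.

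\subsection{Parameters}

The construction depends on two powers of two, $r\ge8$ and $b\ge r^r$. Here $r$ is the number of levels of recursion. Set
\[
g=b^r,\qquad q=r^4b,\qquad s=2r^2b,\qquad \rho=qg,\qquad \delta=(s+2)g .
\]
Let $\FF$ be the extension of $\FF_q$ of degree $2r$, and let $t=2r\log q$ be its dimension over $\FF_2$. Since $r^4\le\sqrt b$, $3r\le\log b$ and $b\ge2^{24}$, we have
\begin{equation}\label{eq:params}
2rs<q,\qquad 3\delta<\rho,\qquad \rho+g\le|\FF|,\qquad q\le b^2/2,\qquad t\le b .
\end{equation}
Fix disjoint sets $\Lambda,P\subset\FF$ with $|\Lambda|=g$ and $|P|=\rho$. We call their elements \emph{slots} and \emph{parties}. Fix also a set $I\subset\FF_q$ of size $b$.

Let $\tr:\FF\to\FF_2$ be the trace, $\tr(\eta)=\sum_{u=0}^{t-1}\eta^{2^u}$. Fix an $\FF_2$-basis $\omega_1,\dots,\omega_t$ of $\FF$, and let $\omega_1^*,\dots,\omega_t^*$ be its dual basis, so that $\tr(\omega_l^*\eta)$ is the $l$-th coordinate of $\eta$.

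\subsection{Reed--Muller Tables}

Let $2\le m\le 2r^2$. A \emph{grid polynomial} is a polynomial $f\in\FF[X_1,\dots,X_m]$ of degree less than $b$ in each variable. It has total degree at most $s$. Its values on $I^m$ can be prescribed freely, and they determine it. Its \emph{table} $\tab(f)$ is the string of $tq^m$ bits
\[
\tab(f)_{z,l}=\tr(\omega_l^*f(z)),\qquad z\in\FF_q^m,\ l\in[t].
\]
Although the table records only points of $\FF_q^m$, it gives local access to $f$ on all of $\FF^m$. The next lemma is the method of~\cite{BGKM22}, combined with a greedy choice of curves.

\begin{lemma}\label{lem:eval}
There are constants $\kappa_y\in\FF$, for $y\in\FF_q$, with the following property. Let $\zeta_1,\dots,\zeta_R\in\FF^m$, where $R\le q^{m-2}$. Then there are points $z_{j,y}\in\FF_q^m$ such that every grid polynomial $f$ satisfies
\[
f(\zeta_j)=\sum_{y\in\FF_q}\kappa_y\,f(z_{j,y})\qquad\text{for all } j\in[R],
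\]
and $z_{j,y}\ne z_{j',y'}$ whenever $j\ne j'$.
\end{lemma}
\begin{proof}
Write $\FF=\FF_q(\theta)$, and let $\chi$ be the minimal polynomial of $\theta$ over $\FF_q$. It has degree $2r$ and no root in $\FF_q$. By Lagrange interpolation, there are constants $\kappa_y$ with $p(\theta)=\sum_y\kappa_yp(y)$ for all $p\in\FF[Y]$ of degree less than $q$.

Choose $\gamma_j\in\FF_q[Y]^m$ of degree less than $2r$ with $\gamma_j(\theta)=\zeta_j$. For any $v_j\in\FF_q^m$, the polynomial $f(\gamma_j(Y)+\chi(Y)v_j)$ has degree at most $2rs<q$, and its value at $\theta$ is $f(\zeta_j)$. The identity therefore holds with $z_{j,y}=\gamma_j(y)+\chi(y)v_j$.

Choose $v_1,v_2,\dots$ in turn. At each step, fewer than $Rq\le q^{m-1}$ points have been used. For each $y$, the map $v_j\mapsto z_{j,y}$ is a bijection. So fewer than $q\cdot q^{m-1}$ choices of $v_j$ reuse a point, and some choice reuses none.
\end{proof}

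\section{The Routability Framework}\label{sec:framework}

\subsection{The Working Code}

We define $\FF$-linear spaces $\cW_i\subseteq\FF^{P^i}$ and $\FF$-linear maps $\val:\cW_i\to\FF^{\Lambda^i}$ recursively. Let $\cW_0=\FF$, with $\val$ the identity. For $i\ge1$, write $h\in\FF^{P^i}$ as $(h_\alpha)_{\alpha\in P}$ with $h_\alpha\in\FF^{P^{i-1}}$. Then $h\in\cW_i$ if
\begin{enumerate}
\item each $h_\alpha$ lies in $\cW_{i-1}$, and
\item for each $\mu\in\Lambda^{i-1}$ there is a polynomial $p_\mu$ of degree at most $\delta$ with $p_\mu(\alpha)=\val(h_\alpha)_\mu$ for all $\alpha\in P$.
\end{enumerate}
The polynomials $p_\mu$ are unique, and we set $\val(h)_{(\lambda,\mu)}=p_\mu(\lambda)$ for $\lambda\in\Lambda$.

\begin{lemma}\label{lem:working}
The working code has the following properties.
\begin{enumerate}
\item[(a)] If $\Psi\in\FF[\tau_1,\dots,\tau_i]$ has degree at most $\delta$ in each variable, then $\Psi|_{P^i}\in\cW_i$ and $\val(\Psi|_{P^i})=\Psi|_{\Lambda^i}$.
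\item[(b)] For each $\lambda\in\Lambda^i$ there is a vector $\Gamma^\lambda\in\FF^{P^i}$ such that, for all $h,h',h''\in\cW_i$,
\[
\sum_{j\in P^i}\Gamma^\lambda_j\,h_jh'_jh''_j=\val(h)_\lambda\val(h')_\lambda\val(h'')_\lambda .
\]
\item[(c)] If $h\in\cW_i$ and $\val(h)\ne0$, then $h$ has weight at least $g^i$.
\end{enumerate}
\end{lemma}
\begin{proof}
All three statements are trivial for $i=0$, and we use induction.

For (a), the inductive hypothesis applies to each $\Psi(\alpha,\cdot)$, and we take $p_\mu=\Psi(\cdot,\mu)$.

For (b), let $\lambda\in\Lambda$ and $\mu\in\Lambda^{i-1}$. Choose Lagrange coefficients with $p(\lambda)=\sum_{\alpha\in P}\Gamma^\lambda_\alpha p(\alpha)$ whenever $\deg p<\rho$, and put $\Gamma^{(\lambda,\mu)}_{(\alpha,j)}=\Gamma^\lambda_\alpha\Gamma^\mu_j$. Summing over $j$ first gives $\sum_\alpha\Gamma^\lambda_\alpha\,(p_\mu p'_\mu p''_\mu)(\alpha)$. This equals $(p_\mu p'_\mu p''_\mu)(\lambda)$ because $3\delta<\rho$.

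For (c), some $p_\mu$ is nonzero. Hence $\val(h_\alpha)\ne0$ for at least $\rho-\delta\ge g$ parties $\alpha$.
\end{proof}

\subsection{Routable Encodings}

Call a matrix \emph{$D$-sparse} if each row and each column has at most $D$ nonzero entries. Under addition of matrices these bounds add, and under multiplication they multiply.

\begin{definition}
An encoding $(\cC,\dec)$ of $K$ bits with length $n$ is \emph{$(i,D)$-routable} if, for every map $\varphi:\Lambda^i\to[K]$, there is a $D$-sparse matrix $M_\varphi\in\FF^{P^i\times n}$ such that, for all $c\in\cC$,
\[
M_\varphi c\in\cW_i\qquad\text{and}\qquad\val(M_\varphi c)_\lambda=\dec(c)_{\varphi(\lambda)}\quad\text{for all }\lambda\in\Lambda^i .
\]
\end{definition}

The map $\varphi$ need not be injective. Truncation preserves routability. Routability also takes care of one of the two distances.

\begin{lemma}\label{lem:xdist}
An $(i,D)$-routable encoding has $X$-distance at least $g^i/D$.
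\end{lemma}
\begin{proof}
Suppose $\dec(c)_A=1$, and let $\varphi$ be the constant map with value $A$. By Lemma~\ref{lem:working}(c), $M_\varphi c$ has weight at least $g^i$. Its weight is also at most $D$ times that of $c$.
\end{proof}

\subsection{From Routing to CCZ Circuits}

A $\CCZ$ circuit multiplies a basis state by $(-1)^{p}$, where the \emph{phase polynomial} $p$ has one cubic monomial for each gate.

\begin{proposition}\label{prop:cubic}
Let $\cE$ be an $(r,D)$-routable encoding of $K$ bits. Let $p$ be the phase polynomial of a circuit of at most $K$ $\CCZ$ gates on the message bits of three blocks. Then there is a list of ordered triples of physical coordinates of the three blocks such that:
\begin{enumerate}
\item on any codewords $c^1,c^2,c^3$, the sum over the list of the products of the three bits equals $p(\dec c^1,\dec c^2,\dec c^3)$;
\item each physical coordinate occurs at most $3D^3(K/g^r+10)$ times in the list, counted with multiplicity.
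\end{enumerate}
\end{proposition}
\begin{proof}
Order the three targets of each gate by block. This gives the gate one of ten types $(a_1,a_2,a_3)$, where $1\le a_1\le a_2\le a_3\le3$. Split the circuit into at most $K/g^r+10$ batches, each having at most $g^r$ gates of a single type.

Fix a batch, and index its gates by a set $S\subseteq\Lambda^r$. For $\nu=1,2,3$, let $\varphi_\nu(\lambda)$ be the $\nu$-th target of gate $\lambda\in S$, and extend $\varphi_\nu$ arbitrarily to $\Lambda^r$. Choose $\xi\in\FF$ with $\tr\xi=1$, and put $w=\xi\sum_{\lambda\in S}\Gamma^\lambda$. The products of message bits lie in $\FF_2$, so Lemma~\ref{lem:working}(b) gives
\begin{equation}\label{eq:cubic}
\sum_{\lambda\in S}\ \prod_{\nu=1}^3\dec(c^{a_\nu})_{\varphi_\nu(\lambda)}
=\tr\Bigl(\sum_{j\in P^r}w_j\prod_{\nu=1}^3(M_{\varphi_\nu}c^{a_\nu})_j\Bigr).
\end{equation}
Expand the three matrix products. The trace is $\FF_2$-linear, so the right side becomes a sum of products of three physical bits with coefficients in $\FF_2$. Put the triples with coefficient $1$ in the list.

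A given bit occurs in at most $D$ rows of $M_{\varphi_\nu}$. In each of these rows it is multiplied by at most $D^2$ pairs of bits. Summing over $\nu$, it occurs at most $3D^3$ times for this batch. Concatenating the lists of all batches proves the claim.
\end{proof}

\section{Constructing Routable Encodings}\label{sec:construction}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:tech}
For all $r$ and $b$ as in Section~\ref{sec:prelim}, there is a $g^r$-private, $(r,g^4)$-routable encoding of $K=t\,b^{\,r^2+5r+6}$ bits with length $n\le2r^{8r^2}K$. In particular,
\[
g^r\le K\le g^{r+6}\qquad\text{and}\qquad n\le g^{r+15}.
\]
\end{theorem}

We give an encoding with no privacy, then the two operations described in the introduction, and then the recursion.

\subsection{Routing without Privacy}

\begin{lemma}\label{lem:public}
Suppose $m\le2r^2$ and $t\rho^i\le q^{m-2}$. There is an $(i,qt^2)$-routable encoding of $tb^m$ bits with length $tq^m$ whose map $\dec$ is a bijection.
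\end{lemma}
\begin{proof}
Index the message $x$ by $I^m\times[t]$. Let $f$ be the grid polynomial with $f(z)=\sum_lx_{z,l}\,\omega_l$ for $z\in I^m$, and encode $x$ as $c=\tab(f)$.

Suppose slot $\lambda\in\Lambda^i$ requests the bit $\varphi(\lambda)=(z_\lambda,l_\lambda)$. For $0\le u<t$, let $f^{(u)}$ be obtained by raising the coefficients of $f$ to the power $2^u$. Then $f^{(u)}(\zeta^{2^u})=f(\zeta)^{2^u}$, where powers of vectors are taken coordinatewise. By interpolation on $\Lambda^i$, choose $\beta_u\in\FF[\tau_1,\dots,\tau_i]$ and $\gamma_u\in\FF[\tau_1,\dots,\tau_i]^m$, of degree less than $g$ in each variable, with
\[
\beta_u(\lambda)=(\omega^*_{l_\lambda})^{2^u}\qquad\text{and}\qquad\gamma_u(\lambda)=z_\lambda^{2^u}.
\]
The polynomial $\Psi=\sum_u\beta_u\cdot f^{(u)}(\gamma_u)$ has degree at most $(s+1)g\le\delta$ in each variable. Moreover,
\[
\Psi(\lambda)=\sum_u\bigl(\omega^*_{l_\lambda}f(z_\lambda)\bigr)^{2^u}=\tr\bigl(\omega^*_{l_\lambda}f(z_\lambda)\bigr)=x_{\varphi(\lambda)}.
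\]
By Lemma~\ref{lem:working}(a), it remains to write $\Psi|_{P^i}$ as a sparse matrix times $c$.

For $j\in P^i$, let $\zeta_{j,u}\in\FF^m$ be the unique point with $\zeta_{j,u}^{2^u}=\gamma_u(j)$. These $t\rho^i$ points do not depend on $x$. Apply Lemma~\ref{lem:eval} to all of them together, obtaining points $z_{j,u,y}$. The Frobenius map is additive and fixes bits, so
\[
\Psi(j)=\sum_u\beta_u(j)\,f(\zeta_{j,u})^{2^u}
=\sum_{u,y,l}\beta_u(j)\,(\kappa_y\omega_l)^{2^u}\,c_{z_{j,u,y},\,l}.
\]
This sum has at most $qt^2$ terms, and different values of $j$ use disjoint sets of bits.
\end{proof}

\subsection{Increasing Privacy by Sharing}

\begin{lemma}\label{lem:share}
Let $2\le m\le2r^2$. Suppose $\cE=(\cC,\dec)$ is a $d$-private, $(i-1,D)$-routable encoding of $tq^m$ bits with length $n$. Then there is a $gd$-private, $(i,qtD)$-routable encoding of $b^m$ bits with length $\rho n$.
\end{lemma}
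\begin{proof}
Say that $\Phi\in\FF[\tau,X_1,\dots,X_m]$ \emph{shares} the message $x\in\FF_2^{I^m}$ if it has degree less than $2g$ in $\tau$, degree less than $b$ in each $X_a$, and
\[
\Phi(\lambda,z)=x_z\qquad\text{for all }\lambda\in\Lambda,\ z\in I^m .
\]
Thus the whole message is present in every slot. The encodings of $x$ are the tuples $(c_\alpha)_{\alpha\in P}\in\cC^P$ for which some $\Phi$ sharing $x$ satisfies
\[
\dec(c_\alpha)=\tab\bigl(\Phi(\alpha,\cdot)\bigr)\qquad\text{for all }\alpha\in P .
\]
These conditions are $\FF_2$-linear. Since $\rho\ge2g$, the tuple determines $\Phi$, and hence $x$. Surjectivity is the case $J=\emptyset$ of the next paragraph.

\emph{Privacy.} Fix $x$ and a set $J$ of fewer than $gd$ coordinates. Call a party \emph{heavy} if at least $d$ of its coordinates are in $J$. There are fewer than $g$ heavy parties. Choose $w(\tau)$ of degree less than $2g$ that equals $1$ on $\Lambda$ and $0$ at every heavy party. Let $f$ be the grid polynomial that equals $x$ on $I^m$. Then $\Phi=w(\tau)f(X)$ shares $x$. A heavy party has the zero table, so we may take $c_\alpha=0$. For every other party, the privacy of $\cE$ gives a valid $c_\alpha$ that vanishes on $J$.

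\emph{Routing.} Fix $\varphi:\Lambda\times\Lambda^{i-1}\to I^m$. For each $\mu\in\Lambda^{i-1}$, choose a curve $\gamma_\mu\in\FF[\tau]^m$ of degree less than $g$ with $\gamma_\mu(\lambda)=\varphi(\lambda,\mu)$ for all $\lambda\in\Lambda$. The polynomial
\[
p_\mu(\tau)=\Phi(\tau,\gamma_\mu(\tau))
\]
has degree at most $2g+sg=\delta$, and $p_\mu(\lambda)=x_{\varphi(\lambda,\mu)}$.

Apply Lemma~\ref{lem:eval}, with $R=1$, to each point $\gamma_\mu(\alpha)$. This gives points $z_{\alpha,\mu,y}$, independent of $\Phi$, with
\begin{equation}\label{eq:share}
p_\mu(\alpha)=\sum_y\kappa_y\,\Phi(\alpha,z_{\alpha,\mu,y})=\sum_{y,l}\kappa_y\omega_l\,\dec(c_\alpha)_{z_{\alpha,\mu,y},\,l}.
\end{equation}
The coefficients $\kappa_y\omega_l$ do not depend on $\mu$, so one party can handle all $\mu$ together. Define requests to $\cE$ by $\varphi_{\alpha,y,l}(\mu)=(z_{\alpha,\mu,y},l)$, and set
\[
h_\alpha=\sum_{y,l}\kappa_y\omega_l\,M_{\varphi_{\alpha,y,l}}\,c_\alpha .
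\]
Since $\cW_{i-1}$ is $\FF$-linear, $h_\alpha\in\cW_{i-1}$. By~\eqref{eq:share}, $\val(h_\alpha)_\mu=p_\mu(\alpha)$. Hence $h=(h_\alpha)_\alpha$ lies in $\cW_i$, and $\val(h)_{(\lambda,\mu)}=x_{\varphi(\lambda,\mu)}$. The matrix that produces $h$ is block diagonal, and each block is a sum of $qt$ matrices that are $D$-sparse.
\end{proof}

\subsection{Increasing the Message Length by Masking}

Each bit of a Reed--Muller table may depend on the entire message. It is therefore not enough for every $d$ bits of the mask to be independent. The mask must also hide all combinations of fewer than $d$ table bits. A random sparse mask does so.

\begin{lemma}\label{lem:mask}
Let $U\ge2$ and $d\ge1$ be integers. Suppose we are given:
\begin{enumerate}
\item an $(i,D_1)$-routable encoding $(\cC_1,\dec_1)$ of $K$ bits with length $2\le n_1\le2^{U/2}$, where $\dec_1$ is a bijection;
\item a $d$-private, $(i,D_2)$-routable encoding $(\cC_2,\dec_2)$ of $32dU$ bits with length $n_2$.
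\end{enumerate}
Then there is a $d$-private, $(i,D_1+UD_2)$-routable encoding of $K$ bits with length $n_1+n_2$.
\end{lemma}
\begin{proof}
Choose functions $\psi_1,\dots,\psi_U:[K]\to[32d]$ independently and uniformly. Index the second message, the \emph{seed} $\sigma$, by $[U]\times[32d]$. Define a binary matrix $H$ by
\[
(H\sigma)_A=\sum_{u=1}^U\sigma_{u,\psi_u(A)} .
\]
The new encoding has $\cC=\cC_1\times\cC_2$ and $\dec(c_1,c_2)=\dec_1(c_1)+H\dec_2(c_2)$.

\emph{Routing.} Given $\varphi$, put $\varphi_u(\lambda)=(u,\psi_u(\varphi(\lambda)))$. Writing $M^1$ and $M^2$ for the routing matrices of the two given encodings, use
\[
M_\varphi(c_1,c_2)=M^1_\varphi c_1+\sum_{u=1}^UM^2_{\varphi_u}c_2 .
\]
This is $(D_1+UD_2)$-sparse, and it routes correctly by linearity, for every choice of the $\psi_u$.

\emph{A condition for privacy.} Since $\dec_1$ is a bijection, coordinate $j$ of $c_1\in\cC_1$ equals $a_j\cdot\dec_1(c_1)$ for a fixed $a_j\in\FF_2^K$. Let $\mathcal A$ be the set of nonzero vectors that are sums of fewer than $d$ of the $a_j$. We claim that the encoding is $d$-private provided that
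\begin{equation}\label{eq:condition}
a^{\top}H\ne0\qquad\text{for all }a\in\mathcal A .
\end{equation}
Fix $x$ and a set $J$ of fewer than $d$ coordinates. Let $V$ be the span of the $a_j$ for those $j\in J$ that are coordinates of $\cC_1$. By~\eqref{eq:condition}, the map $a\mapsto a^\top H$ is injective on $V$. Hence there is a seed $\sigma$ with $a^\top H\sigma=a\cdot x$ for all $a\in V$. The word $c_1$ encoding $x+H\sigma$ then vanishes on $J$. By privacy of the second encoding, $\sigma$ has an encoding $c_2$ that vanishes on $J$. Finally, $\dec(c_1,c_2)=x$, which proves the claim.

\emph{The condition holds with high probability.} Fix $a\ne0$, and let $w$ be the smaller of $d$ and the weight of $a$. Think of $\psi_u$ as throwing the support of $a$ into $32d$ buckets. Then $a^\top H=0$ means that, for every $u$, every bucket receives an even number of elements. We show that this has probability at most $2^{-w}$ for each $u$.

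Choose $w$ elements of the support, and condition on where all the others land. Let $O$ be the set of buckets that currently hold an odd number of elements. If $|O|>w$, the event is impossible. Otherwise, throw the $w$ chosen elements one at a time. Call a throw a \emph{repeat} if it lands in $O$ or in the bucket of an earlier chosen element. Given the past, a throw is a repeat with probability at most $2w/(32d)\le1/16$. For all buckets to end up even, each throw that is not a repeat must be followed by a repeat in the same bucket. Different non-repeats use different buckets, so at least $w/2$ throws must be repeats. This has probability at most $2^w16^{-w/2}=2^{-w}$.

It follows that $\Pr[a^\top H=0]\le2^{-Uw}$. For $w<d$, there are at most $K^w\le n_1^w$ vectors of weight $w$. For $w=d$, we use $|\mathcal A|\le n_1^d$. So~\eqref{eq:condition} fails with probability at most
\[
\sum_{w=1}^d\bigl(n_12^{-U}\bigr)^w\le\sum_{w=1}^d2^{-Uw/2},
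\]
which is less than $2^{1-U/2}\le1$.
\end{proof}

\subsection{The Recursion}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Put $U=b/32$ and $m_i=(r+4)(i+1)+2$. For $0\le i\le r$ we have $m_i\le m_r=r^2+5r+6\le2r^2$. We construct encodings $\cE_0,\dots,\cE_r$ such that
\begin{quote}
$\cE_i$ encodes $tb^{m_i}$ bits, has length at most $2tq^{m_i}$, is $g^i$-private, and is $(i,b^{4i})$-routable.
\end{quote}
Let $\cE_0$ be the identity encoding of $tb^{m_0}$ bits. It is $1$-private. It is $(0,1)$-routable, since a single request is served by reading one bit. Now let $1\le i\le r$, and suppose that $\cE_{i-1}$ is given.

\emph{Step 1: sharing.} Let $m=ri+1$. Since $r^r\le b$,
\[
q^{m}=b^{ri+1}(r^r)^{4i}r^4\le b^{(r+4)i+2}=b^{m_{i-1}}.
\]
We may therefore truncate $\cE_{i-1}$ to $tq^m$ bits and apply Lemma~\ref{lem:share}. The result is $g^i$-private and $(i,qt\,b^{4(i-1)})$-routable. Its length is at most $2\rho tq^{m_{i-1}}$, and it encodes $b^m=32g^iU$ bits.

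\emph{Step 2: the unprotected part.} Since $t\le q$ and $\rho\le q^{r+1}$, we have $t\rho^i\le q^{(r+1)i+1}\le q^{m_i-2}$. Lemma~\ref{lem:public} gives an $(i,qt^2)$-routable encoding of $tb^{m_i}$ bits with length $n_1=tq^{m_i}$. Using~\eqref{eq:params}, $3r\le\log b$ and $b\ge2^{24}$, we get
\[
\log n_1\le(2r^2+1)\cdot2\log b\le(\log b)^3\le b/64=U/2 .
\]

\emph{Step 3: masking.} Apply Lemma~\ref{lem:mask} to these two encodings, with $d=g^i$, and call the result $\cE_i$. It encodes $tb^{m_i}$ bits and is $g^i$-private. Since $2\rho\le q^{r+4}=q^{m_i-m_{i-1}}$, its length is at most
\[
tq^{m_i}+2\rho tq^{m_{i-1}}\le2tq^{m_i}.
\]
By~\eqref{eq:params}, its routing matrices have sparsity at most
\[
qt^2+Uqt\,b^{4(i-1)}\le b^4/2+b^{4i}/64\le b^{4i}.
\]
This completes the induction.

The encoding $\cE_r$ has $K=tb^{m_r}$ and $n\le2r^{4m_r}K\le2r^{8r^2}K$, and it is $(r,g^4)$-routable. Finally, $K=g^r\cdot tb^{5r+6}\le g^{r+6}$ and $r^{8r^2}\le b^{8r}=g^8$, which give the remaining bounds.
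\end{proof}

\begin{remark}
All parties at a given level use the same encoding, so only $r$ masks are sampled. They all satisfy~\eqref{eq:condition} except with probability at most $r2^{1-b/64}$. Only the privacy depends on this event. Given the masks, $M_\varphi$ is computed deterministically in time $\mathrm{poly}(n)$. Indeed, the recursion makes $O((\rho qtU)^r)=\mathrm{poly}(n)$ calls, each consisting of interpolation and the greedy search of Lemma~\ref{lem:eval}.
\end{remark}

\section{Qubit Codes with Transversal Layers}\label{sec:main}

We now use Theorem~\ref{thm:tech} in two regimes. For Theorem~\ref{thm:main1} we let $r$ grow. For Theorem~\ref{thm:main2} we fix $r$ and let $b$ grow.

\subsection{Nearly Good Codes with Depth One}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Let $r\ge8$ range over the powers of two, and set $b=r^r$. Take the encoding of Theorem~\ref{thm:tech}, and repeat each coordinate $\Omega=g^{19}$ times. The resulting code has $k=K\ge g^r$ and $n\le g^{r+34}$. Its $Z$-distance is at least $g^r$ by Lemma~\ref{lem:privacy}. Its $X$-distance is at least $\Omega g^{r-4}\ge g^r$ by Lemma~\ref{lem:xdist}. Thus $k,d\ge n/g^{34}$.

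We have $\log g=r^2\log r$ and $\log n\ge r\log g=r^3\log r$. Therefore
\[
(\log n)^{2/3}(\log\log n)^{1/3}\ge r^2(\log r)^{2/3}(\log r)^{1/3}=\log g,
\]
which gives the stated parameters.

Given a logical circuit of at most $k$ gates, apply Proposition~\ref{prop:cubic} to the encoding before repetition. Each coordinate occurs at most $3g^{12}(g^6+10)\le\Omega$ times in the list. Assign a different copy of the coordinate to each occurrence, and apply $\CCZ$ to every resulting triple. Each triple consists of three distinct qubits, and the triples are pairwise disjoint, so the circuit has depth one. On codewords, all copies of a coordinate agree. The circuit therefore has the required phase.
\end{proof}

\subsection{Good Codes with Small Depth}

For fixed $r$, Theorem~\ref{thm:tech} already gives constant rate. It remains to make the distance linear. We use two known existence results.

\begin{fact}[Gilbert--Varshamov bound for CSS codes~\cite{CS96}]\label{fact:gv}
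For every sufficiently large $W$ there is a $[[2W,W,\ge W/16]]_2$ CSS code. We denote its encoding by $\cI_W$.
\end{fact}

This is the bound at relative distance $1/32$, where the achievable rate $1-2h_2(1/32)$ exceeds $1/2$; here $h_2$ is the binary entropy.

\begin{fact}[\cite{MSS18}]\label{fact:ram}
For all $V\ge1$ and $\Delta\ge3$ there is a $\Delta$-regular bipartite Ramanujan multigraph with $V$ vertices on each side. By the expander mixing lemma, the number of edges between sets $S_L$ and $S_R$ on opposite sides is at most $\Delta|S_L||S_R|/V+2\sqrt{\Delta|S_L||S_R|}$.
\end{fact}

The next lemma is the amplification of~\cite{AEL95,BGG24}. We include the proof in order to track routability.

\begin{lemma}\label{lem:ael}
Let $\cE$ be a $d$-private, $(r,D)$-routable encoding of $K$ bits with length $n$ and $X$-distance at least $d$. Let $W$ be an integer, large enough for Fact~\ref{fact:gv}, with $2^8n/d\le W\le n$. Then there is an $(r,8W^2D)$-routable encoding of $K$ bits with length $n'\le8n$ whose privacy and $X$-distance are both at least $2^{-11}n'$.
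\end{lemma}
\begin{proof}
Let $V=\lceil n/W\rceil\le2n/W$, and take a graph from Fact~\ref{fact:ram} with $\Delta=2W$. Pad a codeword $c$ of $\cE$ with zeros, and split it into $V$ pieces of $W$ bits, one for each left vertex. Encode each piece with $\cI_W$, and place the resulting $2W$ bits on the edges at that vertex. At each right vertex, encode the $2W$ incident bits with $\cI_{2W}$. The new code consists of all words $c'$ obtainable in this way. Its length is $n'=4WV\le8n$.

Extend the two inner decoding maps linearly to all strings. Then $c=Nc'$ for a fixed binary matrix $N$ with row weights at most $2W\cdot4W$ and column weights at most $2W\cdot W$. The matrices $M_\varphi N$ give the claimed routability.

Let $J$ be a set of fewer than $2^{-11}n'=2^{-9}WV$ coordinates. Let $S_R$ be the set of right vertices with at least $W/8$ coordinates in $J$, so that $|S_R|<V/64$. Let $S_L$ be the set of left vertices with at least $W/16$ edges to $S_R$. By Fact~\ref{fact:ram},
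\[
\frac{W|S_L|}{16}\le\frac{W|S_L|}{32}+2\sqrt{2W|S_L||S_R|}.
\]
Hence $W|S_L|\le2^{13}|S_R|<2^7V\le d$. So the pieces at $S_L$ contain fewer than $d$ coordinates of $c$.

For privacy, choose an encoding $c$ of the given message that vanishes on these pieces, and encode those pieces by zero. Encode every other piece so that it vanishes on its edges to $S_R$, using the privacy of $\cI_W$. All edges at $S_R$ now carry zero, so we encode these vertices by zero. Encode every other right vertex so that it vanishes on $J$, using the privacy of $\cI_{2W}$. The resulting word vanishes on $J$.

For the $X$-distance, suppose that $c'$ is supported in $J$. By the $X$-distance of $\cI_{2W}$, the edges at each right vertex outside $S_R$ carry zero. By the $X$-distance of $\cI_W$, each piece outside $S_L$ is zero. So $c$ has weight less than $d$, and its message is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
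Fix a power of two $r\ge142/\varepsilon$, and let $b$ range over the sufficiently large powers of two. The encoding of Theorem~\ref{thm:tech} has length at most $g^{r+15}$. Its privacy and, by Lemma~\ref{lem:xdist}, its $X$-distance are at least $g^{r-4}$. Apply Lemma~\ref{lem:ael} with $W=g^{20}$, obtaining an $(r,g^{45})$-routable encoding. Then repeat each coordinate three times. The final code has
\[
k=K\ge\frac{n}{48\,r^{8r^2}}\qquad\text{and}\qquad d\ge2^{-13}n ,
\]
so it is asymptotically good.

Consider a logical circuit of at most $k$ gates. Proposition~\ref{prop:cubic}, applied before the repetition, gives a list in which each coordinate occurs at most $\Omega=6g^{141}$ times. For the $\nu$-th entry of each triple, use the $\nu$-th copy of that coordinate. Each triple then defines a $\CCZ$ gate on three distinct qubits. Each gate shares a qubit with fewer than $3\Omega$ other gates, and all the gates commute. Greedy coloring arranges them in
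\[
3\Omega\le g^{142}\le n^{142/r}\le n^\varepsilon
\]
layers. A circuit of $G$ gates is a product of $\lceil G/k\rceil$ circuits of at most $k$ gates.
\end{proof}

\begin{remark}\label{rem:both}
Given two encodings of $K$ bits, we can store the message in both, using the code $\{(c_1,c_2):\dec_1(c_1)=\dec_2(c_2)\}$. The lengths add, each distance is at least the smaller of the two original values, and a diagonal logical circuit for either half remains valid. For fixed $r$, doubling $b$ changes our $K$ by a bounded factor. After truncation, our codes can thus be paired with those of~\cite[Theorem~1.1]{HVWZ25b}. This gives a good family on which any single $\CCZ$ gate has depth one and any $k$ gates have depth at most $n^\varepsilon$.
\end{remark}

\subsection{Near-Optimality of the Depth}

A standard counting argument shows that the dependence on $G$ cannot be improved by much.

\begin{proposition}\label{prop:lower}
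Consider any code with $n$ physical and $k\ge3$ logical qubits, and let $G\le\binom k3$. Some circuit of at most $G$ logical $\CCZ$ gates on one block has no implementation by physical $\CCZ$ gates on that block in depth less than $G/(n\log n)$.
\end{proposition}
\begin{proof}
The subsets of $G$ fixed triples give $2^G$ logical unitaries that are distinct even up to a global phase. A physical layer is determined by a product of disjoint $3$-cycles on $[n]$, so there are at most $n^n$ layers, including the empty one. If depth $D$ suffices for all these unitaries, then $n^{nD}\ge2^G$.
\end{proof}

\appendix

\section{Arbitrary Layers in the Diagonal Clifford Hierarchy}\label{app}

Fix $L\ge1$. An \emph{elementary level-$L$ gate} acts on $\ell$ qubits, where $1\le\ell\le L$, and multiplies $|x_1,\dots,x_\ell\rangle$ by
\[
\exp\bigl(2\pi\mathrm{i}\,v\,x_1\cdots x_\ell/2^{L+1-\ell}\bigr)
\]
for some integer $v$. Up to global phases, these gates generate the diagonal gates in level $L$ of the Clifford hierarchy~\cite{CGK17}. For $L=3$ they are the powers of $T$, controlled-$S$ and $\CCZ$.

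\begin{theorem}
For each fixed $L$ there is an infinite family of $[[n,k,d]]_2$ CSS codes with
\[
k,\,d\ge n\cdot2^{-O_L((\log n)^{2/3}(\log\log n)^{1/3})}
\]
and the following property. Every circuit of at most $k$ elementary level-$L$ gates on the logical qubits of $L$ code blocks is implemented exactly by a depth-one circuit of physical elementary level-$L$ gates.
\end{theorem}

The encoding is the same as before, and only identity~\eqref{eq:cubic} changes. Multiplication properties of higher degree are also the source of the finer phases in~\cite{LWC26,SJ26}.

\begin{proof}
Take the encoding of Theorem~\ref{thm:tech} with $b=r^r$ and $r^2>2^{L+1}$, and put $D=g^4$. Split the logical circuit into at most $g^6+O_L(1)$ batches. Each batch has at most $g^r$ gates, all with the same $\ell$ and the same tuple of blocks $(a_1,\dots,a_\ell)$. Fix a batch, and put $e=L+1-\ell$. Since $\ell2^{e-1}\le2^{L-1}$ and $\delta\le4r^2bg$, we have $\ell2^{e-1}\delta<\rho$.

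\emph{Lifting the multiplication property.} Let $R$ be the Galois ring of characteristic $2^e$ with $R/2R=\FF$. It is a free $\ZZ_{2^e}$-module with a basis containing $1$, so there is a $\ZZ_{2^e}$-linear map $\Theta:R\to\ZZ_{2^e}$ with $\Theta(1)=1$. For $\eta\in\FF$, define $[\eta]=\tilde\eta^{\,2^{e-1}}$, where $\tilde\eta\in R$ is any lift. This does not depend on the lift, because squaring turns a congruence modulo $2^u$ into one modulo $2^{u+1}$ for $u\ge1$. Note that $[0]=0$ and $[1]=1$.

Fix lifts of the points of $P\cup\Lambda$. Their pairwise differences are units, so Lagrange interpolation works over $R$, with coefficients $\tilde\Gamma^\lambda_\alpha$. Given $p_1,\dots,p_\ell\in\FF[\tau]$ of degree at most $\delta$, lift them to $R[\tau]$ without raising their degrees. Interpolating $(\tilde p_1\cdots\tilde p_\ell)^{2^{e-1}}$, which has degree less than $\rho$, gives
\[
\prod_{\nu=1}^\ell[p_\nu(\lambda)]=\sum_{\alpha\in P}\tilde\Gamma^\lambda_\alpha\prod_{\nu=1}^\ell[p_\nu(\alpha)].
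\]
The induction of Lemma~\ref{lem:working}(b) now gives vectors $\tilde\Gamma^\lambda\in R^{P^r}$, for $\lambda\in\Lambda^r$, such that
\[
\sum_{j\in P^r}\tilde\Gamma^\lambda_j\prod_{\nu}[h^\nu_j]=\prod_\nu[\val(h^\nu)_\lambda]\qquad\text{for all }h^1,\dots,h^\ell\in\cW_r .
\]
Index the gates of the batch by slots $\lambda\in S$, with coefficients $v_\lambda$ and targets $\varphi_\nu(\lambda)$. Put $w=\sum_{\lambda\in S}v_\lambda\tilde\Gamma^\lambda$. Then, in $\ZZ_{2^e}$,
\begin{equation}\label{eq:lift}
\sum_{\lambda\in S}v_\lambda\prod_{\nu}\dec(c^{a_\nu})_{\varphi_\nu(\lambda)}
=\Theta\Bigl(\sum_{j\in P^r}w_j\prod_\nu\bigl[(M_{\varphi_\nu}c^{a_\nu})_j\bigr]\Bigr).
\end{equation}

\emph{The physical gates stay in level $L$.} Regard the physical bits as elements of $\{0,1\}\subset R$, and reduce all polynomials in them to multilinear form. Say that such a polynomial has \emph{order at most $\ell'$} if, for each $u>\ell'$, all its coefficients of degree $u$ are divisible by $2^{u-\ell'}$. Under multiplication, these bounds on the order add.

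Squaring preserves the class of polynomials of order at most $1$ without constant term. Indeed, the square of a single term stays in the class. The cross term of two monomials of degrees $u$ and $u'$ has degree at most $u+u'$, and its coefficient is divisible by $2\cdot2^{u-1}\cdot2^{u'-1}=2^{u+u'-1}$.

Each factor $[(M_{\varphi_\nu}c^{a_\nu})_j]$ is obtained by repeatedly squaring a linear form over $R$ in at most $D$ bits. It therefore has order at most $1$, and the right side of~\eqref{eq:lift} has order at most $\ell$. After multiplication by $2\pi/2^e$, a term of degree $u\le L$ contributes an angle that is a multiple of $2\pi/2^{L+1-u}$. It is thus an elementary level-$L$ gate. Terms of degree greater than $L$ vanish.

\emph{Depth.} A given bit appears in the summands for at most $LD$ values of $j$, and each summand involves at most $LD$ bits. So the bit occurs in at most $(2LD)^L$ gates per batch, and in at most $\Omega=g^{O_L(1)}$ gates overall. Repeat each coordinate $\Omega$ times, and give each occurrence its own copy. The circuit then has depth one. The code has $k,d\ge g^{r-4}$ and $n\le g^{r+O_L(1)}$, and the estimate of $\log g$ in the proof of Theorem~\ref{thm:main1} gives the stated parameters.
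\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AEL95} N.~Alon, J.~Edmonds and M.~Luby. Linear time erasure codes with nearly optimal recovery. FOCS 1995.

\bibitem{BGG24} T.~Bergamaschi, L.~Golowich and S.~Gunn. Approaching the quantum Singleton bound with approximate error correction. STOC 2024.

\bibitem{BGKM22} V.~Bhargava, S.~Ghosh, M.~Kumar and C.~K.~Mohapatra. Fast, algebraic multivariate multipoint evaluation in small characteristic and applications. STOC 2022. arXiv:2111.07572.

\bibitem{CS96} A.~R.~Calderbank and P.~W.~Shor. Good quantum error-correcting codes exist. Phys. Rev. A 54, 1098 (1996).

\bibitem{CGK17} S.~X.~Cui, D.~Gottesman and A.~Krishna. Diagonal gates in the Clifford hierarchy. Phys. Rev. A 95, 012329 (2017).

\bibitem{EK09} B.~Eastin and E.~Knill. Restrictions on transversal encoded quantum gate sets. Phys. Rev. Lett. 102, 110502 (2009).

\bibitem{FY92} M.~Franklin and M.~Yung. Communication complexity of secure computation. STOC 1992.

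\bibitem{GaG26} J.~Gasnier and V.~Gu\'emard. Quantum group codes for non-Clifford logic: enhanced decoding, addressability and parallelizability. arXiv:2606.27211.

\bibitem{GG25} L.~Golowich and V.~Guruswami. Asymptotically good quantum codes with transversal CCZ gates. STOC 2025.

\bibitem{Gue25} V.~Gu\'emard. Good quantum codes with addressable and parallelizable transversal non-Clifford gates. arXiv:2510.19809.

\bibitem{GJ25} J.~Guyot and S.~Jaques. On the addressability problem on CSS codes. arXiv:2502.13889.

\bibitem{HVWZ25a} Z.~He, V.~Vaikuntanathan, A.~Wills and R.~Y.~Zhang. Quantum codes with addressable and transversal non-Clifford gates. arXiv:2502.01864.

\bibitem{HVWZ25b} Z.~He, V.~Vaikuntanathan, A.~Wills and R.~Y.~Zhang. Asymptotically good quantum codes with addressable and transversal non-Clifford gates. arXiv:2507.05392.

\bibitem{HHG13} R.~Henry, Y.~Huang and I.~Goldberg. One (block) size fits all: PIR and SPIR with variable-length records via multi-block queries. NDSS 2013.

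\bibitem{IKOS04} Y.~Ishai, E.~Kushilevitz, R.~Ostrovsky and A.~Sahai. Batch codes and their applications. STOC 2004.

\bibitem{KMRS17} S.~Kopparty, O.~Meir, N.~Ron-Zewi and S.~Saraf. High-rate locally correctable and locally testable codes with sub-polynomial query complexity. J. ACM 64 (2017).

\bibitem{LLHL26} Y.~Li, Z.~Li, Z.~Han and Z.-W.~Liu. Parallelizable and addressable transversal non-Clifford gates on good quantum LDPC codes. arXiv:2609.26691.

\bibitem{LWC26} T.~Lin, B.~Wu and B.~Cheng. Asymptotically good quantum codes with addressable transversal T gates. arXiv:2609.35129.

\bibitem{MSS18} A.~W.~Marcus, D.~A.~Spielman and N.~Srivastava. Interlacing families IV: bipartite Ramanujan graphs of all sizes. SIAM J. Comput. 47 (2018).

\bibitem{Mei26} A.~Meiburg. Constant rate codes with fully addressable transversal T: good codes, sparse checks. arXiv:2609.38996.

\bibitem{Ngu25} Q.~T.~Nguyen. Good binary quantum codes with transversal CCZ gate. STOC 2025.

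\bibitem{SJ26} R.~San-Jos\'e. Asymptotically good binary triorthogonal codes and higher-level transversal gates. arXiv:2609.08203.

\bibitem{Sha79} A.~Shamir. How to share a secret. Commun. ACM 22 (1979).

\bibitem{Sie04} A.~Siegel. On universal classes of extremely random constant-time hash functions. SIAM J. Comput. 33 (2004).

\bibitem{TZ26} S.~J.~S.~Tan and G.~Zhu. Addressable transversal CCZ gates on almost good quantum LDPC codes and nearly optimal magic state protocols. arXiv:2611.23762.

\bibitem{WHY25} A.~Wills, M.-H.~Hsieh and H.~Yamasaki. Constant-overhead magic state distillation. Nature Physics (2025).

\bibitem{Proj26} Addressable transversal gates from the diagonal Clifford hierarchy on asymptotically good projective quantum LDPC codes. arXiv:2612.44030.

\end{thebibliography}

\end{document}
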